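\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem*{ex}{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Shock profiles for the Enskog equation]{Shock profiles of arbitrary strength for the Enskog equation at arbitrary density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study planar shock profiles for the Enskog equation of a dense gas of hard spheres. The correlation factor is either constant or of the density-dependent form for which Takata and Takahashi proved the $H$-theorem. It may blow up at a limiting density. We show that a profile with a given upstream equilibrium exists if and only if that equilibrium is supersonic. Neither the strength of the shock nor the density is assumed small. The profile is positive and bounded, decays faster than any power of the velocity, and converges to the two Rankine--Hugoniot Maxwellians. Its locally averaged density stays away from the limiting density. The proof uses a nonlocal entropy flux as a Lyapunov functional in the space variable. We apply the result to the Boltzmann--Enskog gas and to the Carnahan--Starling gas.
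\end{abstract}

\maketitle

\section{Introduction}

The internal structure of a shock wave is a classical problem of kinetic theory. For a dilute gas, it asks for a solution of the steady Boltzmann equation
\begin{equation}\label{Boltz}
v_1\partial_xf=Q_{\rm Boltz}(f,f),\qquad x\in\R,\ v\in\R^3,
\end{equation}
which joins two different Maxwellians at $x=\pm\infty$. Caflisch and Nicolaenko \cite{CN} constructed such solutions for weak shocks. Liu and Yu \cite{LY} proved their positivity, and M\'etivier and Zumbrun \cite{MZ} gave another construction. Weak profiles have since been obtained for the Landau equation \cite{ABN} and for gas mixtures \cite{DLZ}. All these results are perturbative. Strong profiles are known for simplified models, such as those of Broadwell \cite{Caf} and of Perthame and Tadmor \cite{Gol}. We refer to \cite{DLZ} for a recent account.

When the molecules fill an appreciable part of the volume, \eqref{Boltz} is replaced by the equation of Enskog \cite{Ens}. The centers of two colliding spheres are now one diameter apart, so the equation is nonlocal in space and the gas is no longer ideal. The Cauchy problem has a large-data theory, see for example \cite{AC}. Shock profiles were computed by Frezzotti \cite{Fre}, who found good agreement with molecular dynamics, and by Montanero et al.\ \cite{MLGS}. Abramov \cite{Abr} studied them in the Navier--Stokes approximation. We know of no published existence theorem at the kinetic level, even for weak shocks. Our first question is therefore whether Enskog profiles exist at all Mach numbers and all densities.

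A second question concerns the equation of state. A realistic pressure law, such as that of Carnahan and Starling \cite{CS}, requires a correlation factor that depends on the density and becomes infinite at a limiting density. Enskog's own choice of this factor does not come with an $H$-theorem. The revised factor of van Beijeren and Ernst \cite{vBE} does, as R\'esibois showed \cite{Res}, but it is given by an infinite series. Takata and Takahashi \cite{TT1,TT2} recently found an explicit factor that has an $H$-theorem and reproduces a prescribed hard-core equation of state. Do strong profiles exist when this factor is singular?

We answer both questions. Take the molecular mass, the molecular diameter and Boltzmann's constant equal to one. By Galilean invariance, a traveling wave may be assumed steady. We thus consider
\begin{equation}\label{Model}
v_1\partial_xf=Q(f):=Q^+(f)-\nu_ff,
\end{equation}
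where
\begin{align*}
Q^+(f)(x,v)&=\int_{\Sp}\int_{\R^3}Y(x,x-n_1)\,B\,f(x,v')f(x-n_1,w')\dd w\dd n,\\
\nu_f(x,v)&=\int_{\Sp}\int_{\R^3}Y(x,x+n_1)\,B\,f(x+n_1,w)\dd w\dd n.
\end{align*}
Here $B=((v-w)\cdot n)_+$, $v'=v-((v-w)\cdot n)n$ and $w'=w+((v-w)\cdot n)n$. Let $\rho=\int f\dd v$ be the number density, and let
\[
\bar\rho(x)=\frac34\int_{-1}^1(1-z^2)\rho(x+z)\dd z
\]
be its mean over a ball of radius one. The correlation factor of \cite{TT1} is
\begin{equation}\label{Y}
Y(x,y)=\tfrac12\big(\lambda(x)+\lambda(y)\big),\qquad \lambda(x)=\chi(\bar\rho(x)),
\end{equation}
with a given function $\chi$. We set
\[
b=\frac{2\pi}3,\qquad Z(\rho)=1+b\rho\chi(\rho),\qquad G(\rho)=\int_0^\rho\chi .
\]
We write $X\asymp X'$ when $X/X'$ lies between two positive constants.

\begin{assumption}\label{Assum}
The function $\chi\in C^1([0,\rho_c))$ is positive and satisfies the following.
\begin{description}
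\item[(A1)] Either $\rho_c=\infty$ and $\chi(\rho)\asymp(1+\rho)^\beta$ with $\beta\ge0$, or $\rho_c<\infty$ and $\chi(\rho)\asymp(\rho_c-\rho)^{-\beta}$ with $\beta\ge2$.
\item[(A2)] The function $\Gamma(\rho)=\rho\big(1+\rho Z'/Z+\tfrac23Z\big)$ is nondecreasing.
\end{description}
\end{assumption}

Condition (A2) holds whenever $Z$ is a power series with nonnegative coefficients, because $\ln Z(e^t)$ is then convex. With the packing fraction $\eta=\pi\rho/6$, Assumption \ref{Assum} therefore covers:
\begin{enumerate}
\item[(i)] the Boltzmann--Enskog equation, $\chi=1$;
\item[(ii)] polynomials $\chi$ with nonnegative coefficients and $\chi(0)>0$;
\item[(iii)] the Percus--Yevick contact value $\chi=(1+\eta/2)(1-\eta)^{-2}$;
\item[(iv)] the Carnahan--Starling contact value $\chi=(1-\eta/2)(1-\eta)^{-3}$, for which $Z=1+\sum_{k\ge1}(k^2+3k)\eta^k$.
\end{enumerate}

By an \emph{equilibrium} we mean a Maxwellian $\rho(2\pi T)^{-3/2}e^{-|v-ue_1|^2/2T}$ with constants $0<\rho<\rho_c$, $u\in\R$ and $T>0$. Its pressure $p$, specific entropy $s$ and sound speed $a$ are given by
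\begin{equation}\label{EOS}
p=\rho TZ,\qquad s=\tfrac32\ln T-\ln\rho-bG(\rho),\qquad a^2=T\big(Z+\rho Z'+\tfrac23Z^2\big).
\end{equation}
Throughout the paper Assumption \ref{Assum} is in force. We fix an upstream equilibrium $M=M_-$ with parameters $(\rho_-,u_-,T_-)$, where $u_->0$, and put $m=\rho_-u_-$. We prove that a shock profile starting from $M_-$ exists exactly when $u_->a_-$.

Several of our tools come from earlier work. The entropy balance is a steady, integrated form of the $H$-theorem of \cite{TT1,TT2}. Correcting an entropy by integrals over the interaction range to obtain a Lyapunov functional in the wave variable, and then identifying the limits of translates, is the technique used by Zhang, Wang and Liu \cite{ZWL} for lattice epidemic waves. For the steady Boltzmann equation, entropy fluxes and entropy production are used in \cite{AN,BGH}. We also use a Povzner inequality \cite{Pov}, plane integrals and weighted bounds in the manner of Carleman, Arkeryd and Maslova \cite{Car,Ark,Mas}, and an analogue of Lions' compactness of the gain term \cite{Lio}.

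Two points are specific to the present problem. The first is a truncation that keeps the mass flux equal to $m$ on the whole line. The nonlocal term in the entropy balance is then an exact derivative, and no convexity of the free energy is needed. The second is the density bound. The entropy production forces a highly compressed region to be long, and the collisional momentum transfer forces it to be cold. A long cold region cannot carry the energy flux of a supersonic state.

Section 2 introduces the fluxes, the entropy functional and the truncated problem. Section 3 proves existence, and Section 4 proves nonexistence for $u_-\le a_-$. Section 5 gives two applications and discusses what remains open. The a priori estimates are proved in the appendices.

\section{Preliminaries}

We write $\jp v=(1+|v|^2)^{1/2}$ and
\[
\check v=(-v_1,v_2,v_3),\quad \tau(v)=\frac{|v_1|}{\jp v},\quad \widetilde M(v)=M(v)+M(\check v),\quad |g|_k=\operatorname*{ess\,sup}\jp v^k|g| .
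\]
Conservation of energy gives $\jp{v'}\le\jp v\jp w$ and $\jp v\le\jp{v'}\jp{w'}$.

\begin{defn}\label{Def}
A function $f\ge0$ on $\R\times\R^3$ is \emph{admissible} if it is invariant under orthogonal transformations of $(v_2,v_3)$, if $|f|_k<\infty$ for all $k$, and if $\sup\bar\rho<\rho_c$. It \emph{solves} \eqref{Model} on an interval if, for a.e.\ $v$, the function $f(\cdot,v)$ is Lipschitz there and satisfies \eqref{Model} almost everywhere. It is \emph{positive} if, for a.e.\ $v$, we have $f(x,v)>0$ for all $x$. A \emph{shock profile} is a nonconstant positive admissible solution on $\R$ such that $f(x,\cdot)$ converges in $L^1(\R^3)$ to equilibria as $x\to\pm\infty$.
\end{defn}

If $f$ is admissible, then $|Q(f)|_k<\infty$ for all $k$. Hence, on an interval where $f$ is a solution,
\begin{equation}\label{Holder}
|f(x,v)-f(x',v)|\le C_k\jp v^{-k}\min\{1,|x-x'|/|v_1|\}.
\end{equation}
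In particular $x\mapsto f(x,\cdot)$ is H\"older continuous there with values in $L^1(\jp v^k\dd v)$, for every $k$.

\subsection{Fluxes and equilibria}
In collision integrals we always use the notation
\[
y=x+n_1,\quad A=f(x,v)f(y,w),\quad A'=f(x,v')f(y,w'),\quad \dd\Omega=Y(x,y)B\dd x\dd n\dd v\dd w .
\]
For fixed $n$, the map $(v,w)\mapsto(v',w')$ is an orthogonal involution that reverses the sign of $(v-w)\cdot n$. Therefore
\begin{equation}\label{Weak}
\iint Q(f)\phi\dd v\dd x=\int\big(\phi(x,v')-\phi(x,v)\big)A\dd\Omega .
\end{equation}
The \emph{exchange} $(x,v,n,w)\mapsto(y,w,-n,v)$ preserves $A$, $A'$ and $\mathrm d\Omega$, and swaps $v'$ with $w'$. If $f$ is admissible and $\int v_1f\dd v=m$ for a.e.\ $x$, then
\begin{equation}\label{Key}
\iint B(A-A')\dd v\dd w=\iint (v-w)\cdot n\,A\dd v\dd w=mn_1\big(\rho(y)-\rho(x)\big).
\end{equation}

For $\phi\in\operatorname{span}\{1,v_1,v_2,v_3,|v|^2\}$, define the flux
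\[
F_\phi(X)=\int v_1\phi f(X,v)\dd v+\int_{x<X<y}\big(\phi(v)-\phi(v')\big)A\dd\Omega .
\]
Apply \eqref{Weak} to $\phi(v)\one_{(X_1,X_2)}(x)$. Pairs with both points in $(X_1,X_2)$ cancel under the exchange, and we find that $F_\phi$ is constant on every interval where $f$ is a solution. The fluxes of $v_2$ and $v_3$ vanish by symmetry. We put $P=F_{v_1}$ and $E=F_{|v|^2/2}$. Note that
\begin{equation}\label{P}
P=\int v_1^2f(X,v)\dd v+\int_{x<X<y}n_1BA\dd\Omega
\end{equation}
is a sum of two nonnegative terms. For an equilibrium with $\rho u=m$, Gaussian integration gives
\[
P=mu+p,\qquad E=m\big(\tfrac12u^2+\tfrac32T+p/\rho\big).
\]
Let $P_-,E_-$ be the fluxes of $M_-$. For an equilibrium $M'$ with fluxes $(m,P',E')$ and entropy $s'$, set
\begin{equation}\label{q0}
q_0(M')=-m(s'-s_-)+\frac{E'-E_--u_-(P'-P_-)}{T_-}.
\end{equation}

\begin{lem}\label{Hug}
At most two equilibria have given fluxes $(m,P,E)$. If there are two, the one of lower density is supersonic and the other is subsonic. If $u_->a_-$, then:
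\begin{enumerate}
\item[(i)] $2mE_->P_-^2$;
\item[(ii)] for $(P,E)$ near $(P_-,E_-)$ there are exactly two such equilibria, and they depend continuously on $(P,E)$;
\item[(iii)] $q_0(M')\ge0$ for every equilibrium $M'$ near $M_-$ with mass flux $m$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\vartheta=1/\rho$. The first two fluxes give $u=m\vartheta$, $p=P-m^2\vartheta$ and $T=p\vartheta/Z$. It remains to solve
\[
\mathcal E(\vartheta):=\tfrac12m^2\vartheta^2+\tfrac32T+p\vartheta=E/m,\qquad 1/\rho_c<\vartheta<P/m^2 .
\]
Differentiation gives
\[
\mathcal E'(\vartheta)=\frac{3\vartheta}{2Z}\big(p\,\Gamma(\rho)-m^2\big)=\frac{3\rho}{2Z}(a^2-u^2).
\]
By (A2), $\Gamma>0$ on $(0,\rho_c)$ and $p\Gamma$ is strictly decreasing in $\vartheta$. So $\mathcal E'$ changes sign at most once, from positive to negative. This proves the first two assertions.

At both ends of the interval $T\to0$, so $\mathcal E$ tends to the value of $P\vartheta-m^2\vartheta^2/2$. This value is at most $P^2/2m^2$, with equality at the right end. If $u_->a_-$, then $\mathcal E'(1/\rho_-)<0$ for $P=P_-$. Assertions (i) and (ii) follow.

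For (iii), regard $e=3T/2$ as a $C^2$ function of $(\vartheta,s)$. By \eqref{EOS}, we have $e_s=T$, $e_\vartheta=-p$, $e_{ss}=2T/3$ and $e_{\vartheta\vartheta}=\rho^2a^2$. Let $\Delta$ denote increments from $M_-$ to $M'$, and let $p'$ be the pressure of $M'$. Then
\begin{align*}
\frac{T_-}m\,q_0(M')&=\Delta e-T_-\Delta s+p'\Delta\vartheta+\tfrac12m^2(\Delta\vartheta)^2\\
&=\tfrac12\rho_-^2(u_-^2-a_-^2)(\Delta\vartheta)^2+\tfrac13T_-(\Delta s)^2+o\big((\Delta\vartheta)^2+(\Delta s)^2\big).\qedhere
\end{align*}
\end{proof}

When $u_->a_-$, we denote by $M_+$ the subsonic equilibrium with fluxes $(m,P_-,E_-)$. This is the Rankine--Hugoniot state, and $\rho_+>\rho_-$.

\subsection{Construction of the entropy flux}
In this subsection $f$ is admissible and $\int v_1f\dd v=m$ for a.e.\ $x$. Let $h(z)=z\ln z-z+1$ and $\varphi=\ln(f/M)$, and put
\[
K(X)=\int v_1Mh(f/M)(X,v)\dd v,\qquad D_J=\frac12\int_{x,y\in J}\big(\sqrt A-\sqrt{A'}\big)^2\dd\Omega .
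\]
We abbreviate $D(X)=D_{(-\infty,X)}$ and $D=D_\R$. Our Lyapunov functional is
\begin{align*}
q(X)={}&K(X)+\int_{x<X<y}\big(\varphi(x,v)-\varphi(x,v')\big)A\dd\Omega+mb\big(G(\bar\rho(X))-G(\rho_-)\big)\\
&-\pi m\iint_{x<X<y<x+1}\lambda(x)(y-x)\big(\rho(y)-\rho(x)\big)\dd y\dd x .
\end{align*}
The collision integrand is taken to be zero where $A=0$. Since $\varphi\le C\jp v^2$, the functional $q$ takes values in $(-\infty,+\infty]$.

Suppose that $f$ is positive and solves \eqref{Model} on $[X_1,X_2]$. Then
\[
Q^+(f)\varphi=v_1\partial_x\big(Mh(f/M)\big)+\nu_ff\varphi .
\]
The positive part of the left side is integrable. Integrating first in $x$ and using Tonelli's theorem, we see that the negative part is integrable too, and that
\begin{equation}\label{Chain}
K(X_2)-K(X_1)=\int_{X_1}^{X_2}\!\!\int Q(f)\varphi\dd v\dd x .
\end{equation}

\begin{lem}\label{Ent}
\textup{(i)} Let $f$ be positive, let $J=(X_1,X_2)$ be bounded, and suppose $Q^+(f)\varphi\in L^1(J\times\R^3)$. Then
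\begin{align*}
\int_J\!\int Q(f)\varphi\le{}&-D_J-mb\big[G(\bar\rho)\big]_{X_1}^{X_2}+\int_{x\in J,\,y\notin J}\big(\varphi(x,v')-\varphi(x,v)\big)A\dd\Omega\\
&+\pi m\iint_{x\in J,\,y\notin J,\,|x-y|<1}\lambda(x)(y-x)\big(\rho(y)-\rho(x)\big)\dd y\dd x .
\end{align*}
\textup{(ii)} If $f$ is an equilibrium $M'$, then $q\equiv q_0(M')$.

\noindent\textup{(iii)} Let $f_i\to f$ in $L^1_{\rm loc}$ and $f_i(X,\cdot)\to f(X,\cdot)$ in $L^1$, with uniform bounds $|f_i|_k\le C_k$ and $\bar\rho_i\le\rho_1<\rho_c$. Then $q(X)$ and $D_J$ are lower semicontinuous along this sequence, for every interval $J$.
\end{lem}

\begin{proof}
(i) By \eqref{Weak} and the exchange, the pairs with $x,y\in J$ contribute $\frac12\int A\ln(A'/A)\dd\Omega$. We use
\[
A\ln(A'/A)\le A'-A-\big(\sqrt A-\sqrt{A'}\big)^2 .
\]
By \eqref{Key}, \eqref{Y} and symmetry in $(x,y)$,
\[
\frac12\int_{x,y\in J}(A'-A)\dd\Omega=-\pi m\iint_{x,y\in J,\,|x-y|<1}\lambda(x)(y-x)\big(\rho(y)-\rho(x)\big)\dd y\dd x .
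\]
The claim follows from
\begin{equation}\label{Exact}
\lambda(x)\int_{x-1}^{x+1}(y-x)\big(\rho(y)-\rho(x)\big)\dd y=\tfrac23\,\partial_xG(\bar\rho(x)).
\end{equation}

(ii) Here $\varphi=\ln M'-\ln M$ is a collision invariant, so $q=F_\varphi+mb(G(\rho')-G(\rho_-))$, where the flux is that of $M'$. The formulas for the fluxes of an equilibrium give
\begin{align*}
F_{\ln M'}&=m\big(\ln\rho'-\tfrac32\ln(2\pi T')-\tfrac32\big),\\
F_{\ln M}&=m\big(\ln\rho_--\tfrac32\ln(2\pi T_-)-\tfrac32\big)-\big(E'-E_--u_-(P'-P_-)\big)/T_- .
\end{align*}
Subtracting, we obtain \eqref{q0}.

(iii) Pass to a subsequence converging almost everywhere. Fatou's lemma applies to $D_J$, and to the term $-\varphi(x,v')A\ge-C\jp{v'}^2A$. All other terms converge by dominated convergence.
\end{proof}

\begin{lem}\label{Liou}
If $D=0$, then $f$ is an equilibrium.
\end{lem}

\begin{proof}
For a.e.\ $(x,n)$ we have $A=A'$ where $B>0$, and hence for a.e.\ $(v,w)$. A collision swaps $v\cdot n$ and $w\cdot n$. Integrating $A=A'$ in $w$ therefore gives two facts about the probability densities $f(x,\cdot)/\rho(x)$. The components of $v$ along $n$ and orthogonal to $n$ are independent, and the law of $v\cdot n$ is the same at $x$ and at $y$.

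The first fact implies that $f(x,\cdot)$ is Maxwellian, by a classical argument. The centered characteristic function $\Phi$ satisfies $\Phi(\xi+\zeta)=\Phi(\xi)\Phi(\zeta)$ whenever $\xi\perp\zeta$. Differentiation at $\zeta=0$ shows that $\Phi$ is radial. The functional equation then gives $\Phi(\xi)=e^{-T|\xi|^2/2}$.

The second fact shows that $u$ and $T$ do not depend on $x$. Finally, $\rho=m/u$.
\end{proof}

\subsection{Truncated problem}
Let $L\ge10$ and $\alpha\ge1$. A \emph{truncated solution} is an admissible $f$ that equals $M$ for $x\notin[0,L]$, solves \eqref{Model} on $[0,L]$, and satisfies
\begin{equation}\label{BC}
f(0,v)=M(v)-M(\check v)+f(0,\check v)\quad(v_1>0),\qquad f(L,v)=\alpha M(v)\quad(v_1<0).
\end{equation}
Since $u_->0$, we have $M(v)>M(\check v)$ for $v_1>0$.

Given $\nu\ge0$ and $S\ge0$, put $W(z,x,v)=\exp\big(-|\int_z^x\nu(t,v)\dd t|/|v_1|\big)$. The solution of $v_1\partial_xg+\nu g=S$ with the conditions \eqref{BC} is
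\begin{equation}\label{Duh}
g(x,v)=\begin{cases}
\alpha M(v)W(L,x,v)+|v_1|^{-1}\int_x^LW(z,x,v)S(z,v)\dd z,&v_1<0,\\[1mm]
\big(M(v)-M(\check v)+g(0,\check v)\big)W(0,x,v)+v_1^{-1}\int_0^xW(z,x,v)S(z,v)\dd z,&v_1>0.
\end{cases}
\end{equation}

\begin{lem}\label{Trunc}
A truncated solution is positive and satisfies $\int v_1f\dd v=m$ for all $x\in\R$. Moreover,
\begin{equation}\label{qD}
q(X)+D(X)\le0
\end{equation}
for $0<X<L$, and $D\le h(\alpha)\int_{v_1<0}|v_1|M\dd v$.
\end{lem}

\begin{proof}
Positivity follows from \eqref{Duh}. By \eqref{BC}, the mass flux at $x=0$ is $m$, and it is constant on $[0,L]$.

For $v_1>0$, put $t=M(\check v)/M(v)\in(0,1)$. Then $(f/M)(0,v)=1-t+t\,(f/M)(0,\check v)$. Since $h$ is convex and $h(1)=0$, it follows that $K(0)\le0$. Since $h\ge0$, we also have $K(L)\ge-h(\alpha)\int_{v_1<0}|v_1|M\dd v$.

Now $\varphi=0$ outside $[0,L]$. Combine \eqref{Chain} with Lemma \ref{Ent}(i), first for $J=(-3,X)$ and then for $J=(-3,L+3)$. This gives $q(X)+D(X)\le K(0)$ and $D\le K(0)-K(L)$.
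\end{proof}

\section{Existence of shock profiles}

The main result of the paper is the following.

\begin{thm}\label{Main}
Let $0<\rho_-<\rho_c$, $T_->0$ and $u_->a_-$. Then \eqref{Model} has a shock profile $f$. It satisfies $\sup\bar\rho<\rho_c$ and, for every $k\ge0$,
\[
0<f(x,v)\le C_k\jp v^{-k},\qquad \lim_{x\to\pm\infty}\int\jp v^k|f(x,v)-M_\pm(v)|\dd v=0 .
\]
Moreover, $0<D\le m(s_+-s_-)$.
\end{thm}

We prove the theorem in four steps.

\medskip
\noindent\textbf{Step 1.} Estimates independent of $L$.

By Lemma \ref{Hug}, we can fix $\varepsilon_0,\gamma>0$ such that
\begin{equation}\label{Near}
|P-P_-|+|E-E_-|\le\varepsilon_0
\end{equation}
has the following consequences. First, $P\le2P_-$ and $E-P^2/2m\ge\gamma$. Second, exactly two equilibria have fluxes $(m,P,E)$. The supersonic one has $q_0\ge0$, and the subsonic one has density greater than $\rho_{\rm mid}:=(\rho_-+\rho_+)/2$.

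Let $\mathcal F$ be the family of all truncated solutions, with any $L\ge10$ and $\alpha\ge1$, whose fluxes on $[0,L]$ satisfy \eqref{Near}. In this step and in Appendices A, B and D, constants are uniform over $\mathcal F$. We write $X\lesssim X'$ for $X\le CX'$.

Formula \eqref{P} gives $\alpha\int_{v_1<0}v_1^2M\dd v\le P$. It also gives $m^2\le\rho P$ on $[0,L]$. Together with Lemma \ref{Trunc}, this shows that
\begin{equation}\label{Basic}
\alpha\le\alpha_0,\qquad \rho\ge c,\qquad D\le C\qquad\text{for all }f\in\mathcal F .
\end{equation}

\begin{lem}\label{Dens}
There is $\rho_1<\rho_c$ such that, for all $f\in\mathcal F$, $x\in\R$ and $k\ge0$,
\[
\bar\rho(x)\le\rho_1,\qquad\int_{x-1}^{x+1}\!\!\int\jp v^kf(z,v)\dd v\dd z\le C_k .
\]
In particular, $Y\asymp1$ and $\nu_f\lesssim\jp v$.
\end{lem}
The proof is in Appendix A.

\begin{lem}\label{Damp}
For $f\in\mathcal F$ and $\nu=\nu_f$, we have $W(z,x,v)\le Ce^{-c|x-z|/\tau(v)}$ for all $x,z\in[0,L]$.
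\end{lem}
The proof is in Appendix B.

For a function $g\ge0$ of $v$ alone, let $Q_0(g)=\iint Bg(v')g(w')\dd w\dd n$, and put
\[
\|g\|=\int\jp v^5g\dd v,\qquad [g]=\sup_{e\in\Sp,\ t\in\R,\ \delta>0}\ \frac1{2\delta}\int_{|v\cdot e-t|<\delta}\jp v^5g\dd v .
\]

\begin{lem}\label{Gain}
For all $v,w\in\R^3$ and $\delta>0$,
\begin{equation}\label{Slab}
\int_{\Sp}B\,\one_{\tau(v')<\delta}\dd n\le2\pi\delta\jp v\jp w .
\end{equation}
Moreover, for $k\ge6$ and with an absolute constant $C$,
\begin{equation}\label{GainEst}
[Q_0(g)]\le\pi\|g\|^2,\qquad |Q_0(g)|_5\le2[g]^2,\qquad |Q_0(g)|_{k-1}\le\frac Ck|g|_5|g|_k+C_k[g]^2 .
\end{equation}
\end{lem}
The proof is in Appendix C.

\begin{lem}\label{Sup}
Every $f\in\mathcal F$ satisfies $|f|_k\le C_k$ for all $k$, and $\nu_f\ge c\jp v$.
\end{lem}
The proof is in Appendix D.

\begin{lem}\label{Comp}
\textup{(i)} Let $f_i$ be admissible, with $\sup_i|f_i|_k<\infty$ for all $k$ and $\sup_{i,x}\bar\rho_i<\rho_c$. Suppose that $f_i(x,\cdot)\rightharpoonup f(x,\cdot)$ weakly in $L^1$ for a.e.\ $x$. Then $\nu_{f_i}\to\nu_f$ pointwise, and $Q^+(f_i)\to Q^+(f)$ strongly in $L^1_{\rm loc}(\R\times\R^3)$.

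\noindent\textup{(ii)} The set of all translates in $x$ of elements of $\mathcal F$ has compact closure $\mathcal S$ in $L^1_{\rm loc}(\R\times\R^3)$.
\end{lem}
The proof is in Appendix E.

The set $\mathcal S$ is translation invariant. Its elements have mass flux $m$ and satisfy $\bar\rho\le\rho_1$, $|f|_k\le C_k$ and $D\le C$. Suppose that $f_i\to f$ in $\mathcal S$, and that $f_i$ solves \eqref{Model} on intervals tending to an open interval $J$. Then $f$ is a solution on $J$. By \eqref{Holder}, $f_i(X,\cdot)\to f(X,\cdot)$ in $L^1$ for every $X\in J$. Hence the fluxes converge. By Lemma \ref{Ent}(iii), inequality \eqref{qD} also passes to the limit on $J$.

\medskip
\noindent\textbf{Step 2.} Truncated solutions at a prescribed distance from $M$.

With the fluxes evaluated at $X=0$, define
\[
\ell(f)=|P-P_-|+|E-E_-|+\int_0^3\!\!\int|f-M|\dd v\dd x .
\]
We claim that for every $L\ge10$ and $0<\varepsilon\le\varepsilon_0$ there is $f\in\mathcal F$, with this value of $L$, such that $\ell(f)=\varepsilon$.

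We work in the Banach space $\mathcal B=L^1(\R^3;C([0,L]))$. Its elements are extended by $M$ outside $[0,L]$. Put $f^*(v)=\sup_{x\in\R}\max\{f(x,v),f(x,\check v)\}$. By Step 1, there are $\rho_2<\rho_c$, $N$ and $\nu_0>0$ such that all $f\in\mathcal F$ satisfy
\begin{equation}\label{Open}
\sup\bar\rho<\rho_2,\qquad\|f^*\|<N,\qquad\inf_{x\in[0,L],\,v\in\R^3}\frac{\nu_f(x,v)}{\jp v}>\nu_0 .
\end{equation}
Note that $M\in\mathcal F$, with $\alpha=1$.

As $z$ runs from $0$ to $1$, let $(t_1,t_2,\alpha)$ run along the polygonal path
\[
(0,0,1)\to(1,0,1)\to(1,1,1)\to(1,1,\alpha_0+1).
\]
Define $\mathcal A_zf$ by \eqref{Duh}, with $\nu=\nu_f$ and
\[
S=t_2Q^+(f)+(1-t_2)(t_1c_f+1-t_1)\nu_fM,\qquad c_f(x)=\frac{\int\nu_ff\dd v}{\int\nu_fM\dd v}.
\]
Then $\mathcal A_0f=M$. If $f\ge0$ satisfies the non-strict form of \eqref{Open}, then
\begin{equation}\label{Maj}
(\mathcal A_zf)^*\le C_0\big(\widetilde M+\jp v^{-1}Q_0(f^*)\big),
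\end{equation}
where $C_0$ depends only on $\rho_2,N,\nu_0,\alpha_0,M$ and $\chi$.

With the constants of \eqref{GainEst}, put
\[
K_1=C_0\big([\widetilde M]+\pi N^2\big),\quad K_2=C_0\big(|\widetilde M|_5+2K_1^2\big),\quad N_k=2C_0\big(|\widetilde M|_k+C_kK_1^2\big),
\]
and $k_0=\max\{6,2CC_0K_2\}$. Let $\mathcal C$ be the set of $f\ge0$ in $\mathcal B$ that have the symmetry of Definition \ref{Def} and satisfy
\[
[f^*]\le K_1,\quad|f^*|_5\le K_2,\quad|f^*|_k\le N_k\ \ (k\ge k_0),\quad|v_1\partial_xf|\le K_3\jp v^{-5}\ \text{ on }[0,L].
\]
This set is closed and convex. Let $U$ consist of those $f\in\mathcal C$ that satisfy \eqref{Open} and $\ell(f)<\varepsilon$. The decay in $v$ is uniform on $\mathcal C$. Hence the functionals defining $U$ are continuous on $\mathcal C\cap\{\sup\bar\rho\le\rho_2\}$, and $U$ is open in $\mathcal C$.

For $f\in\overline U$, inequalities \eqref{Maj} and \eqref{GainEst} show that $\mathcal A_zf$ satisfies the first three conditions defining $\mathcal C$. Its differential equation then gives the fourth, if $K_3$ is chosen large enough. Thus $\mathcal A_z(\overline U)\subset\mathcal C$, and $M\in U$.

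The map $(z,f)\mapsto\mathcal A_zf$ is continuous and compact on $[0,1]\times\overline U$. Indeed, a sequence in $\overline U$ is equicontinuous in $x$ with values in $L^1$. So a subsequence converges weakly in $L^1$ for every $x$. By Lemma \ref{Comp}(i), the corresponding $\nu$ and $S$ converge in $L^1_{\rm loc}$. Formula \eqref{Duh} and dominated convergence in $v$ then give convergence in $\mathcal B$.

Next we show that $M$ is the only fixed point in $\overline U$ while $\alpha=1$. Such a fixed point is positive and solves
\[
v_1\partial_xf=t_2Q(f)+(1-t_2)\nu_f\big(t_1(c_fM-f)+(1-t_1)(M-f)\big).
\]
If $t_2>0$, then $t_1=1$, so the right side conserves mass and the mass flux is $m$. Multiply by $\varphi$, use $\int\nu_f(f-c_fM)\dd v=0$, and argue as in Lemma \ref{Trunc}. We obtain
\[
t_2D+(1-t_2)\int_0^L\!\!\int\nu_f\Big(t_1(f-c_fM)\ln\frac f{c_fM}+(1-t_1)(f-M)\varphi\Big)\le K(0)-K(L)\le0 .
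\]
All terms on the left are nonnegative. If $t_2>0$, Lemma \ref{Liou} gives $f=M$. If $t_1<1$, the last term gives $f=M$. In the remaining case $f=c_fM$. Then $\partial_xf=0$, and the condition at $L$ gives $f=M$.

We finish with the usual transversality argument (see \cite{GD}). Let $\Sigma$ be the compact set of all $f\in\overline U$ that are fixed by some $\mathcal A_z$. Suppose $\Sigma\subset U$. Choose a continuous $\omega:\mathcal C\to[0,1]$ with $\omega=1$ on $\Sigma$ and $\omega=0$ off $U$. The map equal to $\mathcal A_{\omega(f)}f$ on $\overline U$ and to $M$ elsewhere is a compact continuous self-map of $\mathcal C$. By Schauder's theorem it has a fixed point. This point lies in $\Sigma$, so it is fixed by $\mathcal A_1$. It is therefore an element of $\mathcal F$ with $\alpha=\alpha_0+1$, which contradicts \eqref{Basic}.

Hence some $f\in\Sigma$ lies in $\overline U\setminus U$. Since $f\ne M$, it corresponds to the last segment of the path, and so $f\in\mathcal F$. It then satisfies \eqref{Open}, which leaves only the possibility $\ell(f)=\varepsilon$.

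\medskip
\noindent\textbf{Step 3.} A solution on a half-line that reaches the subsonic branch.

Fix $\varepsilon$ and let $L\to\infty$ in Step 2. Along a subsequence we obtain $f_\varepsilon\in\mathcal S$ that equals $M$ for $x<0$. On $(0,\infty)$ it solves \eqref{Model} and satisfies \eqref{qD}. Its fluxes there obey
\begin{equation}\label{eps}
|P_\varepsilon-P_-|+|E_\varepsilon-E_-|+\int_0^3\!\!\int|f_\varepsilon-M|\dd v\dd x=\varepsilon .
\end{equation}
Thus $f_\varepsilon\not\equiv M$. By Lemma \ref{Liou}, its total dissipation $D_\varepsilon$ is positive.

Take $X_i\to+\infty$ such that $f_\varepsilon(X_i+\cdot)$ converges in $\mathcal S$. Since $D_\varepsilon$ is finite, the limit has zero dissipation. It is therefore an equilibrium $M'$, with fluxes $(m,P_\varepsilon,E_\varepsilon)$. By Lemma \ref{Ent} and \eqref{qD},
\begin{equation}\label{Sel}
q_0(M')\le\liminf_{i\to\infty}q(X_i)\le-D_\varepsilon<0 .
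\end{equation}
By the choice of $\varepsilon_0$, the state $M'$ is the subsonic one, and its density exceeds $\rho_{\rm mid}$. Hence there is a first point $x_\varepsilon>-1$ at which $\bar\rho_\varepsilon(x_\varepsilon)=\rho_{\rm mid}$.

\medskip
\noindent\textbf{Step 4.} The profile and its limits.

Let $f\in\mathcal S$ be a limit of $f_\varepsilon(x_\varepsilon+\cdot)$ along a sequence $\varepsilon\to0$. If $x_\varepsilon\to\infty$, then $f$ solves \eqref{Model} on $\R$. Otherwise we may assume that $x_\varepsilon\to x_*<\infty$. Then $f$ is a solution on $(-x_*,\infty)$, and \eqref{eps} gives $f=M$ for $x<3-x_*$. Now $Q(f)(x,\cdot)$ depends only on the values of $f$ on $[x-2,x+2]$. So $f$ is also a solution on $(-\infty,1-x_*)$, and again on all of $\R$.

In both cases $f$ has fluxes $(m,P_-,E_-)$ and satisfies \eqref{qD} for large $X$. Furthermore,
\[
\bar\rho(0)=\rho_{\rm mid},\qquad\bar\rho(x)\le\rho_{\rm mid}\quad\text{for }x\le0 .
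\]
Thus $f$ is neither $M_-$ nor $M_+$, and Lemma \ref{Liou} gives $0<D<\infty$.

As in Step 3, every limit of translates $f(X_i+\cdot)$ with $|X_i|\to\infty$ is $M_-$ or $M_+$. If $X_i\to-\infty$, the bound on $\bar\rho$ forces the limit to be $M_-$. If $X_i\to+\infty$, the argument of \eqref{Sel} gives $q_0\le-D<0$ for the limit. Since $q_0(M_-)=0$, the limit is $M_+$, and $m(s_+-s_-)\ge D$. Compactness and the uniform decay in $v$ now give the stated convergence.

It remains to prove positivity. We have $v_1\partial_xf\ge-C\jp vf$. So if $f(\cdot,v)$ is positive at one point, it stays positive in the direction of $v_1$. Along suitable sequences $X_i\to\pm\infty$, we have $f(X_i,v)\to M_\pm(v)>0$ for a.e.\ $v$. Hence $f$ is positive, and Theorem \ref{Main} is proved. \qed

\section{Nonexistence of shock profiles}

The same functional shows that the condition $u_->a_-$ is necessary.

\begin{thm}\label{Non}
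If $0<u_-\le a_-$, then no shock profile of \eqref{Model} tends to $M_-$ as $x\to-\infty$.
\end{thm}

\begin{proof}
Suppose that $f$ is such a profile, with limit $M'$ at $+\infty$. Then $f$, $M_-$ and $M'$ have the same fluxes. Apply \eqref{Chain} and Lemma \ref{Ent}(i) on $(X_1,X)$, and let $X_1\to-\infty$. The translates $f(X_1+\cdot)$ tend to $M$, for which $\varphi=0$. By Fatou's lemma, used as in Lemma \ref{Ent}(iii), the collision term at $X_1$ has nonpositive upper limit. The other terms at $X_1$ converge to their values for $M$. This gives \eqref{qD} for every $X$.

Letting $X\to+\infty$, we find $m(s'-s_-)\ge D$. By Lemma \ref{Liou}, $D>0$. Thus $s'>s_-$, and in particular $M'\ne M_-$. By Lemma \ref{Hug}, $M'$ is supersonic and $M_-$ is its subsonic partner. Theorem \ref{Main}, applied with upstream state $M'$, gives $s_->s'$. This is a contradiction.
\end{proof}

\section{Applications and discussion}

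We state the results for two standard gases.

\begin{ex}
For the Boltzmann--Enskog equation, $Y\equiv1$ and $p=\rho T(1+b\rho)$. Assumption \ref{Assum} holds with $\rho_c=\infty$ and $\beta=0$.
\end{ex}

\begin{cor}
Let $\rho_-,u_-,T_->0$. The Boltzmann--Enskog equation has a shock profile with upstream state $M_-$ if and only if
\[
u_-^2>T_-\Big(1+2b\rho_-+\tfrac23(1+b\rho_-)^2\Big).
\]
\end{cor}

In this example, the second variation of the free energy with respect to the density has Fourier symbol $T\big(1/\rho+\widehat{\one_{|x|<1}}(\xi)\big)$. This symbol changes sign when $\rho$ is large. The corollary includes those densities.

\begin{ex}
For the Carnahan--Starling gas, $Z=(1+\eta+\eta^2-\eta^3)(1-\eta)^{-3}$. Assumption \ref{Assum} holds with $\rho_c=6/\pi$ and $\beta=3$.
\end{ex}

\begin{cor}
Let $u_-,T_->0$, and let the upstream packing fraction be $\eta\in(0,1)$. Equation \eqref{Model}, with the factor \eqref{Y} and the Carnahan--Starling contact value, has a shock profile with upstream state $M_-$ if and only if
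\[
\frac{u_-^2}{T_-}>\frac{1+4\eta+4\eta^2-4\eta^3+\eta^4}{(1-\eta)^4}+\frac23\,\frac{(1+\eta+\eta^2-\eta^3)^2}{(1-\eta)^6}.
\]
Along the profile, $\sup_x\pi\bar\rho(x)/6<1$.
\end{cor}

In summary, the thermodynamic sound speed is the exact threshold for the existence of shock profiles in the whole class described by Assumption \ref{Assum}.

Some questions are left open. We do not prove uniqueness, stability, or a rate of convergence to $M_\pm$. The identity \eqref{Exact} uses the form \eqref{Y}, so the theorems do not cover Enskog's original midpoint factor or the revised factor of \cite{vBE}. Condition (A1) excludes the van der Waals covolume law, for which $\beta=1$. Finally, our constants are not claimed to be uniform as $\rho_-\to0$, so we draw no conclusion about the Boltzmann equation \eqref{Boltz}.

\appendix

\section{Proof of Lemma \ref{Dens}}

Let $f\in\mathcal F$. We use \eqref{Basic} and $\inf\chi>0$ throughout. For every unit interval $I$,
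\begin{equation}\label{Bony}
\int_{x\in I,\ [x,y]\cap[0,L]\ne\emptyset}n_1^2BA\dd\Omega\le C,
\end{equation}
where $[x,y]$ is the segment joining $x$ and $y$. For pairs inside $[0,L]$, this follows by integrating \eqref{P} in $X$. For pairs on opposite sides of an endpoint, it follows from \eqref{P} at that endpoint. The exchange takes care of $n_1<0$. For all pairs not included in \eqref{Bony}, we have $A=A'=M(v)M(w)$.

Define
\[
r(x)=\int_x^{x+1/4}\rho,\qquad u(x)=\frac m{4r(x)},\qquad\theta(x)=\frac1{r(x)\sqrt{\lambda(x)}},\qquad H(x)=1+G(\bar\rho(x)).
\]
Thus $r\ge c$, and $u(x)e_1$ is the mean velocity on $[x,x+1/4]$. We will see that $\theta$ bounds the local spread of velocities.

\smallskip
\noindent\emph{1. Neighboring masses are comparable.}
Let $x_2-x_1\in[1/2,5/8]$, and put $J_i=[x_i,x_i+1/4]$ and $r_i=r(x_i)$. In this paragraph, integrals without a written measure are over $x\in J_1$, $y\in J_2$, with respect to $\mathrm dx\dd n\dd v\dd w$. On this region $n_1\in[1/4,7/8]$. Suppose that $\lambda_0\ge c$ satisfies
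\begin{equation}\label{Hyp}
\lambda_0\lesssim Y\ \text{ on }J_1\times J_2,\qquad\lambda_0\int B^2A\lesssim1 .
\end{equation}
The Cauchy--Schwarz inequality gives $\lambda_0\int BA\lesssim(\lambda_0r_1r_2)^{1/2}$. Since $A'\le2A+2(\sqrt A-\sqrt{A'})^2$ and $D\le C$, the same bound holds for $\lambda_0\int BA'$. Now $\int B(A+A')=\int|(v-w)\cdot n|A$. For each $n_1\in[1/4,7/8]$, the azimuthal mean of $|(v-w)\cdot n|$ is at least $c|v-w|$. Hence
\begin{equation}\label{Pair}
\int_{J_1}\!\int_{J_2}\!\iint|v-w|f(x,v)f(y,w)\dd v\dd w\dd y\dd x\lesssim(r_1r_2/\lambda_0)^{1/2}.
\end{equation}

By \eqref{Bony}, condition \eqref{Hyp} holds with $\lambda_0=1$. By Jensen's inequality, the left side of \eqref{Pair} is at least $r_1r_2|u(x_1)-u(x_2)|=m|r_1-r_2|/4$. It follows that $r_1\asymp r_2$. Every shift in $[-1/8,1/8]$ is a difference of two shifts in $[1/2,5/8]$. So the values of $r$ at bounded distance are comparable, and $r\asymp\bar\rho$.

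By (A1), we now have $\lambda\asymp H^{\beta_1}$ and $r\asymp H^{\beta_2}$, where
\[
(\beta_1,\beta_2)=\Big(\frac\beta{\beta+1},\frac1{\beta+1}\Big)\ \text{ if }\rho_c=\infty,\qquad(\beta_1,\beta_2)=\Big(\frac\beta{\beta-1},0\Big)\ \text{ if }\rho_c<\infty .
\]
In both cases,
\begin{equation}\label{thH}
\theta^{-2}=\lambda r^2\asymp H^{\beta_1+2\beta_2},\qquad0<\beta_1+2\beta_2\le2 .
\end{equation}

\smallskip
\noindent\emph{2. The function $H$ varies at most polynomially.}
By \eqref{Exact} and \eqref{Key},
\[
H'(x)=\frac{3\lambda(x)}{4\pi}\int n_1\big(\rho(y)-\rho(x)\big)\dd n=\frac{3\lambda(x)}{4\pi m}\iiint B(A-A')\dd v\dd w\dd n .
\]
Let $I$ be a unit interval, $H_I=\max_IH$ and $0<\delta\le1$. By \eqref{thH}, $\lambda r\lesssim\lambda r^2\lesssim H_I^2$ on $I$. The first expression for $H'$ shows that the directions $|n_1|<\delta$ contribute at most $C\delta^2H_I^2$ to $\int_I|H'|$.

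For $|n_1|\ge\delta$ we use the second expression. Only the pairs in \eqref{Bony} contribute. Since $\lambda(x)\le2Y(x,y)$, we have, on these pairs with $x\in I$,
\[
\int\lambda(x)BA\le\Big(\int\lambda(x)B^2A\Big)^{1/2}\Big(\int\lambda(x)A\Big)^{1/2}\lesssim\delta^{-1}H_I .
\]
We combine this with $D\le C$ and
\[
|A-A'|\le2\sqrt A\,\big|\sqrt A-\sqrt{A'}\big|+\big(\sqrt A-\sqrt{A'}\big)^2 .
\]
The result is
\[
\int_I|H'|\lesssim\delta^2H_I^2+(\delta^{-1}H_I)^{1/2}+1 .
\]
The choice $\delta=H_I^{-3/5}$ gives $\int_I|H'|\lesssim H_I^{4/5}$. Thus $H^{1/5}$ has bounded oscillation on unit intervals. Since $H\ge1$, we get, for all $x,x'\in\R$,
\begin{equation}\label{Temp}
\frac{H(x)}{H(x')}\lesssim(1+|x-x'|)^5,\qquad\frac{\theta(x)}{\theta(x')}\lesssim(1+|x-x'|)^5 .
\end{equation}
In particular, $Y(x,y)\asymp\lambda(x)$ for $|x-y|\le1$. At distance at least $1$ from $[0,L]$ we have $\bar\rho=\rho_-$. So $H,\lambda,r,\theta\asymp1$ outside $(0,L)$.

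Consequently \eqref{Hyp} also holds with $\lambda_0=\lambda(x_1)$. Jensen's inequality in \eqref{Pair} now gives
\[
|u(x_1)-u(x_2)|\lesssim\theta(x_1),\qquad\int_{J_1}\!\int|v-u(x_2)e_1|f\lesssim r(x_1)\theta(x_1).
\]
Chaining these estimates as before, we obtain
\begin{equation}\label{First}
|u(x)-u(x')|\lesssim\theta(x)\ \text{ for }|x-x'|\le1,\qquad\int_{x-1}^{x+1}\!\!\int|v-u(x)e_1|f\lesssim r(x)\theta(x).
\end{equation}

\smallskip
\noindent\emph{3. Higher moments.}
Fix $x_0\in\R$ and an even integer $k\ge4$. Put $\xi=v-u(x_0)e_1$ and $\zeta=w-u(x_0)e_1$, and define $\xi',\zeta'$ likewise. Set
\[
\mu_j(x)=\int|\xi|^jf(x,v)\dd v,\qquad\Theta(x)=\theta(x_0)(1+|x-x_0|)^6,\qquad\psi(x)=e^{-\kappa|x-x_0|},
\]
where $0<\kappa\le1$. By \eqref{Temp} and \eqref{First},
\begin{equation}\label{mu1}
\theta\lesssim\Theta,\qquad\int_{x-1}^{x+1}\mu_1\lesssim r(x)\Theta(x).
\end{equation}
We bound $\mathcal J=\int_\R\psi\int|\xi|^kQ(f)\dd v\dd x$ from below and from above.

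On $[0,L]$ we use the equation and integrate by parts. Since $0<u(x_0)\le C$, we have $|v-u(x_0)e_1|\le|\check v-u(x_0)e_1|$ for $v_1>0$. Therefore \eqref{BC} gives
\[
\int v_1|\xi|^kf(0,v)\dd v\le C,\qquad\int v_1|\xi|^kf(L,v)\dd v\ge-C .
\]
Outside $[0,L]$ we have $Q(f)\ge-\nu_fM\ge-C\jp vM$, by \eqref{First}. At distance greater than $2$ from $[0,L]$ we have $Q(f)=0$. With $\psi_\partial=\psi(0)+\psi(L)$, it follows that
\begin{equation}\label{Jlow}
\mathcal J\ge-C\psi_\partial-C\kappa\int\psi(\mu_{k+1}+\mu_k).
\end{equation}

For the upper bound, let $\Delta=|\xi'|^k+|\zeta'|^k-|\xi|^k-|\zeta|^k$. By \eqref{Weak} and the exchange,
\[
\mathcal J=\frac12\int\Big(\psi(x)\Delta+\big(\psi(y)-\psi(x)\big)\big(|\zeta'|^k-|\zeta|^k\big)\Big)A\dd\Omega .
\]
For $s,t\ge0$ and $j=k/2$, the binomial formula gives $s^j+t^j\le(s+t)^j-st(s+t)^{j-2}$. Apply this with $s=|\xi'|^2\ge|\xi\times n|^2$ and $t=|\zeta'|^2\ge(\xi\cdot n)^2$, for which $s+t=|\xi|^2+|\zeta|^2$. Since $(\xi\cdot n)_+-|\zeta|\le B\le|\xi|+|\zeta|$, we find
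\[
B\Delta\le C\big(|\xi|^k|\zeta|+|\xi||\zeta|^k\big)-|\xi|^{k-4}(\xi\cdot n)_+^3|\xi\times n|^2 .
\]
Suppose that $|n_1|\in[1/2,3/4]$ and $n_1\xi_1\ge0$. Then the azimuthal mean of $(\xi\cdot n)_+^3|\xi\times n|^2$ is positive for $\xi\ne0$, and by compactness it is at least $c|\xi|^5$. The corresponding points $y$ carry mass at least $cr(x)$. Using \eqref{mu1} and $|\psi(y)-\psi(x)|\lesssim\kappa\psi(x)$, we conclude that
\begin{equation}\label{Jup}
\mathcal J\le-(c-C\kappa)\int\psi\lambda r\mu_{k+1}+C\int\psi\lambda r\Theta\mu_k .
\end{equation}

The constants in \eqref{Jlow} and \eqref{Jup} do not depend on $\kappa$. Also $\lambda r\gtrsim1$ and $\lambda r\Theta\gtrsim\sqrt\lambda\gtrsim1$. Fix $\kappa$ small, depending on $k$, and use Young's inequality $\Theta|\xi|^k\le\epsilon|\xi|^{k+1}+C_\epsilon\Theta^{k+1}$. All integrals are finite because $f$ is admissible. We obtain
\[
\int\psi\lambda r\mu_{k+1}\lesssim\int\psi\,\theta^{-2}\Theta^{k+1}+\psi_\partial\lesssim\theta(x_0)^{k-1}.
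\]
The last step uses \eqref{Temp} and $\theta(0),\theta(L)\asymp1$. Since $1/(\lambda r)=r\theta^2$ and $k$ is arbitrary, H\"older's inequality gives
\begin{equation}\label{Mom}
\int_{x_0-2}^{x_0+2}\mu_j\le C_j\,r(x_0)\theta(x_0)^j\qquad\text{for all }j\ge0 .
\end{equation}

\smallskip
\noindent\emph{4. The gas cannot be cold.}
For any fixed $v_0\in\R^3$, the flux of $|v-v_0|^2/2$ on $[0,L]$ is
\[
E-(v_0\cdot e_1)P+\tfrac12m|v_0|^2\ge E-P^2/2m\ge\gamma .
\]
Let $x_0\in[0,L]$. Average this flux over a unit interval $I\subset[0,L]$ containing $x_0$. If $I'$ is the $1$-neighborhood of $I$, we get
\begin{equation}\label{Heat}
\gamma\lesssim\int_{I'}\!\int\Big(|v_0||v-v_0|^2+\lambda(x_0)r(x_0)|v-v_0|^3\Big)f\dd v\dd x .
\end{equation}
Take $v_0=u(x_0)e_1$ and use \eqref{Mom}. The right side is then at most $C\big(\theta(x_0)^2+\theta(x_0)\big)$. Hence $\theta\ge c$ on $[0,L]$, and therefore on $\R$.

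By \eqref{thH}, $H\le C$. Since $G(\rho)\to\infty$ as $\rho\to\rho_c$, this gives $\bar\rho\le\rho_1<\rho_c$. The moment bounds follow from \eqref{Mom}. \qed

\section{Proof of Lemma \ref{Damp}}

Jensen's inequality gives $\int Bf(y,w)\dd w\ge(\rho(y)\,v\cdot n-mn_1)_+$. Integrate this over $\Sp$, and separately over $\{n_1<0\}$. By \eqref{Basic} and Lemma \ref{Dens}, we obtain
\begin{equation}\label{nu}
\nu_f(x,v)\ge c|v|-C,\qquad\nu_f(x,v)\ge c-C|v_1| .
\end{equation}
So there are $V,\delta_0>0$ such that $\nu_f\ge c\jp v$ whenever $|v|\ge V$ or $\tau(v)\le\delta_0$. This proves the lemma for these velocities.

Now let $|v|\le V$ and $\tau(v)\ge\delta_0$. Let $I''\subset[0,L]$ be an interval of length $5$, and let $I$ and $I'$ be the concentric intervals of lengths $1$ and $3$. By \eqref{Heat} with $v_0=v$, the Cauchy--Schwarz inequality and Lemma \ref{Dens},
\[
\gamma^2\lesssim\int_{I'}\!\int|w-v|f(y,w)\dd w\dd y\lesssim\int_{I''}\nu_f(x,v)\dd x .
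\]
The second inequality holds because $I''+n_1\supset I'$ for every $n$, and $\int B\dd n=\pi|v-w|$. Therefore $|\int_z^x\nu_f|\ge c\jp v(|x-z|-5)$. This gives $W\le e^{5c/\delta_0}e^{-c|x-z|/\tau(v)}$. \qed

\section{Proof of Lemma \ref{Gain}}

Fix $v\ne w$. The measure $B\dd n$ has mass $\pi|v-w|$. Under it, $v'$ is uniformly distributed on the sphere with diameter $[v,w]$, and $w'$ is the antipodal point. A slab of width $2\delta$ contains at most the fraction $2\delta/|v-w|$ of this sphere. So
\[
\int B\,\one_{|v'\cdot e-t|<\delta}\dd n\le2\pi\delta .
\]
Since $\jp{v'}\le\jp v\jp w$, this proves \eqref{Slab} and the first inequality in \eqref{GainEst}.

Let $\mathcal Rg(n,t)$ be the integral of $g$ over the plane $\{w\cdot n=t\}$. Writing $w=v-tn+z$ with $z\perp n$ gives Carleman's representation
\begin{equation}\label{Carl}
Q_0(g)(v)=\int_{\Sp}\!\int_0^\infty t\,g(v-tn)\,\mathcal Rg(n,v\cdot n)\dd t\dd n=\int\frac{g(v')}{|v-v'|}\,\mathcal Rg(n,v\cdot n)\dd v',
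\end{equation}
where $n=(v-v')/|v-v'|$ in the last integral. Put $g_5=\jp v^5g$. Then $\jp v^5Q_0(g)\le Q_0(g_5)$ and $\mathcal Rg_5\le[g]$ almost everywhere. Moreover, for a.e.\ $v$,
\[
\int\frac{g_5(v')}{|v-v'|}\dd v'=\frac1{2\pi}\int_{\Sp}\mathcal Rg_5(n,v\cdot n)\dd n\le2[g].
\]
This proves the second inequality.

For the third, antipodal symmetry allows us to restrict $Q_0(g)$ to $|w'|\ge|v'|$, at the cost of a factor $2$. Then $|w'|^2\ge\max\{|v|^2-|v'|^2,|v|^2/2\}$. The integral of $\jp{w'}^{-k}\one_{|w'|\ge R}$ over any plane is at most $2\pi(1+R^2)^{1-k/2}/(k-2)$. We split \eqref{Carl} into two regions.
\begin{itemize}
\item If $|v'|^2\le|v|^2/k$, the plane integral is at most $Ck^{-1}|g|_k\jp v^{2-k}$.
\item If $|v'|^2>|v|^2/k$, it is at most $C_k|g|_k\jp v^{2-k}$, and $g(v')\le\sqrt k\,|g|_5\jp v^{-1}\jp{v'}^{-4}$.
\end{itemize}
Since $\int\jp{v'}^{-4}|v-v'|^{-1}\dd v'\le C\jp v^{-1}$, we obtain
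\[
\jp v^{k-1}Q_0(g)(v)\le\Big(\frac Ck+\frac{C_k}{\jp v}\Big)|g|_5|g|_k .
\]
Use this for $\jp v\ge kC_k$, and the second inequality in \eqref{GainEst} for the remaining $v$. \qed

\section{Proof of Lemma \ref{Sup}}

For $l\in\mathbb Z$, put $f_l(v)=\sup_{l-1\le x\le l+2}\max\{f(x,v),f(x,\check v)\}$. Formula \eqref{Duh} and Lemma \ref{Damp} give
\begin{equation}\label{Loc}
f_l\lesssim\widetilde M+\jp v^{-1}\sum_{i\in\mathbb Z}e^{-c|i-l|}Q_0(f_i).
\end{equation}
The main task is to bound $\mathcal M=\sup_l\|f_l\|$, which is finite for each $f\in\mathcal F$.

On an interval of length at least $1$, a function is bounded by its integral plus its total variation. With $I_l=[l-2,l+3]\cap[0,L]$, the equation therefore gives, for all $\delta>0$,
\begin{equation}\label{BV}
\int_{\tau<\delta}|v_1|\jp v^4f_l\dd v\lesssim\delta+\int_{I_l}\!\int_{\tau<\delta}\big(\jp v^5f+\jp v^4Q^+(f)\big)\dd v\dd x .
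\end{equation}
Taking $\delta=1$ and using Lemma \ref{Dens}, we get
\begin{equation}\label{Fast}
\int_{\tau\ge\sigma}\jp v^5f_l\dd v\le C/\sigma\qquad(0<\sigma<1).
\end{equation}

\smallskip
\noindent\emph{1. Mass does not concentrate at $v_1=0$.}
Fix $x_0\in\R$, and put $\psi(x)=e^{-|x-x_0|}$ and
\[
S_j(\delta)=\int_0^L\psi\int_{\tau<\delta}\jp v^jf\dd v\dd x .
\]
We first note that
\begin{equation}\label{In}
\int_{0<x<L}\psi(x)\,\one_{\tau(v)\ge\sigma,\ \tau(v')<\delta}\,\jp{v'}^4A\dd\Omega\lesssim\delta/\sigma .
\end{equation}
To see this, bound $f(x,v)$ by $f_l(v)$ for $x\in[l,l+1]$, and use $y$ as a variable in place of $x$. Integrate first in $n$, by \eqref{Slab}. Then apply \eqref{Fast} in $v$ and Lemma \ref{Dens} in $(y,w)$, and sum over $l$.

Next we bound from below the rate at which a particle with $\tau(v)<\delta$ leaves this set. Consider only partners with $n_1<0$ and $\tau(w)\ge\sigma_0$. Use $B\ge(v-w)\cdot n$ and integrate in the azimuth. The rate of collisions with these partners is at least
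\[
c\int_{-1}^0|n_1|\int_{\tau(w)\ge\sigma_0}(w_1-v_1)f(x+n_1,w)\dd w\dd n_1\ge cm/2-C\sigma_0-C|v_1| .
\]
Fix $\sigma_0$ so that $C\sigma_0\le cm/4$. By \eqref{Slab}, and by \eqref{Fast} applied to the partner, those of these collisions that end with $\tau(v')<\delta$ have rate at most $C\delta\jp v$. So the rate of leaving is at least $c-C\delta\jp v$.

Now test the equation on $[0,L]$ with $\psi(x)\one_{\tau(v)<\delta}$. By \eqref{BC}, the transport term, including its boundary values, is at least $-C\delta$. Hence the weighted number of particles leaving $\{\tau<\delta\}$ exceeds the number entering by at most $C\delta$. Let $\delta<\sigma<1$. Entries from $\{\tau\ge\sigma\}$ are bounded by \eqref{In}. Entries from $\{\delta\le\tau<\sigma\}$ are bounded using $\nu_f\lesssim\jp v$. Thus
\[
S_0(\delta)\lesssim\delta/\sigma+S_1(\sigma)-S_1(\delta).
\]
Take $\delta_i=2^{-2^i}$ and $(\delta,\sigma)=(\delta_{i+1},\delta_i)$, and sum over $0\le i<j$. Since $S_0$ is monotone, we get $jS_0(\delta_j)\le C$. Also $S_5\le(S_0S_{10})^{1/2}$. Therefore $S_5(\delta)\to0$ as $\delta\to0$, uniformly in $x_0$ and in $f\in\mathcal F$.

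\smallskip
\noindent\emph{2. The bound on $\mathcal M$.}
In the gain term of \eqref{BV}, split the incoming velocity at $\tau=\sqrt\delta$, and apply \eqref{In}. This gives
\[
\sup_l\int_{\tau<\delta}|v_1|\jp v^4f_l\dd v\lesssim\sqrt\delta+\sup_{x_0}S_5(\sqrt\delta).
\]
So the left side is bounded by a function $\omega(\delta)$, independent of $f$, which tends to $0$ with $\delta$.

On the other hand, \eqref{Loc} and \eqref{Slab} give $\int_{\tau<\delta}\jp v^5f_l\le C_1\delta(1+\mathcal M^2)$, with $C_1\ge1$. Cover $\R^3$ by the sets $\{\tau\ge\sigma\}$, $\{\delta\le\tau<\sigma\}$ and $\{\tau<\delta\}$. For all $\delta,\sigma\in(0,1)$, we get
\[
\mathcal M\le\frac C\sigma+\frac{\omega(\sigma)}\delta+C_1\delta(1+\mathcal M^2).
\]
Fix $\sigma$ with $32C_1\omega(\sigma)\le1$. If $\mathcal M\ge1$, the choice $\delta=1/(8C_1\mathcal M)$ gives $\mathcal M\le C/\sigma+\mathcal M/2$. Hence $\mathcal M\le C$.

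\smallskip
\noindent\emph{3. Conclusion.}
Insert the three inequalities \eqref{GainEst} into \eqref{Loc}, one after another. The first gives $\sup_l[f_l]\le C$, and the second gives $\sup_l|f_l|_5\le C$. The third gives
\[
\sup_l|f_l|_k\le\frac Ck\sup_l|f_l|_k+C_k .
\]
The left side is finite. So $|f|_k\le C_k$ for large $k$, and hence for all $k$.

This bound and $\rho\ge c$ imply $\int|w\cdot n|f(y,w)\dd w\ge c$ for all $y$ and $n$. Consequently,
\[
\int Bf(y,w)\dd w\ge\tfrac12(c-mn_1)-C|v\cdot n| .
\]
For $|v|\le V$, the right side is at least $c/4$ on a spherical cap of fixed size, centered at a unit vector orthogonal to both $e_1$ and $v$. Together with \eqref{nu}, this gives $\nu_f\ge c\jp v$. \qed

\section{Proof of Lemma \ref{Comp}}

(i) By dominated convergence, $\bar\rho_i$, $Y_i$ and $\nu_{f_i}$ converge pointwise. For a.e.\ $y$, the Fourier transforms of $(f_i-f)(y,\cdot)$ tend to zero pointwise, and they are bounded in $L^2\cap L^\infty$. Plancherel's theorem in $t$ therefore gives
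\[
\int_{\Sp}\!\int_\R|\mathcal R(f_i-f)(y;n,t)|^2\dd t\dd n=C\int_{\R^3}\frac{|\widehat{f_i}(y,\xi)-\widehat f(y,\xi)|^2}{|\xi|^2}\dd\xi\to0 .
\]
These quantities are uniformly bounded, so the convergence also holds after local integration in $y$. As in \eqref{Carl},
\[
Q^+(f_i)(x,v)=\int_{\Sp}Y_i(x,x-n_1)\Big(\int_0^\infty tf_i(x,v-tn)\dd t\Big)\mathcal Rf_i(x-n_1;n,v\cdot n)\dd n .
\]
The middle factor is uniformly bounded for bounded $v$. Hence replacing $Y_i$ by $Y$ and $\mathcal Rf_i$ by $\mathcal Rf$ causes an error that tends to zero in $L^1_{\rm loc}$. What remains is the integral of $f_i(x,v')$ against a fixed kernel bounded by $C/|v-v'|$. It converges for a.e.\ $(x,v)$, by weak convergence and the uniform decay. Dominated convergence finishes the proof of (i).

(ii) Let $f_i$ be translates of elements of $\mathcal F$. Pass to a subsequence along which the parameters $\alpha_i$ converge, and the endpoints of the translated intervals converge in $[-\infty,\infty]$. By Lemma \ref{Sup} and \eqref{Holder}, we may also assume that $f_i(x,\cdot)$ converges weakly for every $x$ other than the limiting endpoints.

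By (i), along a further subsequence and for a.e.\ $v$, the functions $\nu_{f_i}(\cdot,v)$ and $Q^+(f_i)(\cdot,v)$ are uniformly bounded and converge in $L^1_{\rm loc}(\R)$. By Lemma \ref{Damp}, the contribution of distant points to \eqref{Duh} is uniformly small. Hence $f_i(x,v)$ converges for a.e.\ $(x,v)$, and therefore in $L^1_{\rm loc}$. \qed

\end{document}
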